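\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\TV}{\mathbb A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\CLE}{\mathrm{CLE}_4}
\newcommand{\SLE}{\mathrm{SLE}_4}

\title{Convergence of XOR-Ising loops\\
to level lines of the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The XOR-Ising model is the pointwise product of two independent Ising models.
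Wilson conjectured that its critical loops converge to the level lines of the
Gaussian free field at odd multiples of $\sqrt\pi/2$, and Boutillier and de
Tili\`ere established a discrete analogue of this statement. We prove the
conjecture on the square lattice. In any Jordan domain, the full nested family
of loops converges, as curves and jointly with the height function. We start
from the convergence of double random currents to $\CLE$, due to Duminil-Copin,
Lis and Qian, which does not determine the level of an interface. We show that
this level enters the Loewner equation as a Lipschitz drift, and that spin-flip
symmetry forces the drift to vanish.
\end{abstract}

\section{Introduction}

The \emph{XOR-Ising model} is the product $\tau=\sigma\sigma'$ of two independent
Ising configurations on the same graph. On the basis of simulations, Wilson
\cite{Wil} conjectured that at criticality the loops separating the two values
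of $\tau$ converge to level lines of the Gaussian free field (GFF). Boutillier
and de Tili\`ere \cite{BdT} proved that these loops are distributed as the level
lines of a dimer height function, which converges to the GFF as a random
distribution. As they point out, such a convergence does not control level
lines. In this paper we prove the convergence of the loops themselves.

We work on $\delta\ZZ^2$, with the critical coupling $J=\frac12\log(1+\sqrt2)$.
To define loops at faces with alternating spins, we fix one diagonal in every
face, in an arbitrary deterministic way. The diagonals carry no interaction. The
faces of the dual of this triangulation are called \emph{cells}; there is one
for each vertex. The \emph{XOR loops} are the boundaries between $+$ cells and
$-$ cells. They are simple and disjoint.

The GFF is normalized so that its covariance behaves as
$-\frac1{2\pi}\log|x-y|$. Set
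\[
\lambda=\sqrt{\pi/8},\qquad \alpha=\sqrt2\,\lambda=\sqrt\pi/2 .
\]
The two sides of a level line at level $v$ carry the boundary values
$v\pm\lambda$. We write $\TV[x,y]$ for the two-valued set with values $x$ and
$y$, see Appendix~\ref{app}. Define families of loops $\cL_p$ recursively: $\cL_p$
consists of the loops of $\TV[p-\alpha-\lambda,\,p+\alpha+\lambda]$ together
with, inside each such loop of value $p\pm(\alpha+\lambda)$, the family
$\cL_{p\pm2\alpha}$ of the restricted field. For a zero-boundary GFF $h$, the
family $\cL_0(h)$ is that of the level loops at odd multiples of $\sqrt\pi/2$.

Two families of loops are \emph{$\eps$-close} if there is a partial matching
between them, covering all loops of diameter larger than $\eps$, in which matched
loops are at uniform distance at most $\eps$ up to reparametrization. Let $H$ be
the height function of \cite{BdT} multiplied by $\sqrt\pi$; its definition is
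recalled in Section~\ref{sec:coupling}.

\begin{thm}[Wilson's conjecture]\label{thm:main}
Let $D$ be a Jordan domain. Let $D_\delta\subset\delta\ZZ^2$ be bounded by simple
lattice cycles converging to $\partial D$ as curves, and give the cells outside
$D_\delta$ the spin $+$. If both Ising models have plus boundary conditions, then
$H$ and the family of all XOR loops converge jointly in law to $h$ and
$\cL_0(h)$, where $h$ is the zero-boundary GFF in $D$. If both have free boundary
conditions, the limit is $(h,\cL_\alpha(h))$.
\end{thm}

The spins $\tau$ are independent coin tosses on the clusters of a double random
current, and these clusters converge to $\CLE$ \cite{DLQ1,DLQ2}. Loops of $\CLE$
do not touch each other, so it is the microscopic clusters which decide how large
clusters of equal spin are glued together. In the continuum there is a
one-parameter family of conformally invariant gluing rules, given by the level
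lines at levels in $(-\lambda,\lambda)$ \cite{MSW}. A subsequential limit is not
known to be conformally invariant, so its level could be random and could vary
along the curve. Our main task is to exclude this.

\begin{center}\textbf{Outline}\end{center}

\textbf{Section~\ref{sec:currents}} recalls the coupling of the XOR-Ising model
with double random currents, and extends the convergence theorem of
\cite{DLQ1,DLQ2} to arbitrary simply connected domains.

\textbf{Section~\ref{sec:crossing}} proves crossing estimates which hold up to
rough free boundaries. They give the tightness of interfaces.

\textbf{Section~\ref{sec:exploration}}. We follow an interface in a domain with
free boundary conditions, and trace the clusters that it meets. In any
subsequential limit this is a Loewner chain. Its driving function is that of
Sheffield's exploration of $\CLE$ \cite{She}, up to an unknown drift.

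\textbf{Section~\ref{sec:drift}}. The drift is a Lipschitz function of local
time. Zooming in at a point of differentiability gives another subsequential
limit, with constant drift, and an exact discrete symmetry shows that the
constant is zero. We obtain the following, see Theorem~\ref{thm:chordal}.

\begin{thm}\label{thm:intro}
With free boundary conditions, the XOR interface between two boundary points
converges to the zero level line of $h$, which is an $\SLE(-1,-1)$.
\end{thm}

\textbf{Section~\ref{sec:wilson}}. We iterate this result to find the loops
around a given point, rule out thin loops, and deduce Theorem~\ref{thm:main}.

\begin{rem}
The closest earlier result is that of Duminil-Copin, Lis and Qian
\cite{DLQ1,DLQ2}, which is our main input. It describes the boundaries of current
clusters and leaves Wilson's conjecture open. Alcalde L\'opez, Heeney and Lis
\cite{AHL} and Alcalde L\'opez and Sep\'ulveda \cite{AS26} relate the Ising and
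XOR-Ising fields to two-valued sets; the convergence of XOR interfaces appears in
\cite{AHL} as a prediction. Convergence of heights and of clusters has recently
been obtained in other six-vertex and Ashkin--Teller models
\cite{ADHLM,ADHLM2,OAI}; these results do not concern spin interfaces. For coin
tossing on clusters whose limits do touch each other, see \cite{KSL}. The
continuum explorations that we use are those of Miller, Sheffield and Werner
\cite{MSW}. For the discrete GFF, the corresponding question is settled by the
height gap lemma of Schramm and Sheffield \cite{SS09}, by a different method.

Two restrictions remain. We treat only the square lattice, which is the setting
of \cite{DLQ1,DLQ2}. The honeycomb lattice of Wilson's simulations and the other
isoradial graphs of \cite{BdT} are not covered. Also, we use in an essential way
that the rule defining loops is invariant under $\tau\mapsto-\tau$. We make no
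claim about rules which favor one sign.
\end{rem}

\section{XOR-Ising model and double random currents}\label{sec:currents}

In this section, we collect the discrete properties of the model and the known
facts on its scaling limit. Throughout, $c$ and $C$ denote positive constants.

\subsection{The coupling}\label{sec:coupling}

Let $G$ be a finite plane graph and $w=1/\sqrt2$. A configuration consists of
spins $\tau$ on vertices, spins $\tau^*$ on faces with $\tau^*=+$ on the outer
face, and two sets of edges $\omega\subset\xi$. We require that $\tau$ does not
change along edges of $\xi$, and that $\tau^*$ changes only across edges of
$\omega$. An edge at which $\tau$ or $\tau^*$ changes has weight $w$. Any other
edge has weight $1-w$, $2w-1$ or $1-w$, according as it lies in $\omega$, in
$\xi\setminus\omega$, or outside $\xi$. The probability of a configuration is
proportional to the product of the weights. We call this the \emph{free model}.

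Summing over $\omega$ and $\xi$ gives the mixed contour expansion of \cite{BdT}.
The two percolations are those of the master coupling of \cite{DLQ1}, see also
\cite{Lis,GL,AHL}. We use the following properties, where \emph{cluster} always
means cluster of $\omega$.

\begin{itemize}
\item $\tau$ is the XOR-Ising model with free boundary conditions, and $\omega$ is
the trace of the sourceless double random current. Given $\omega$, the spins of
the clusters are independent fair coins. If clusters are revealed one at a time,
the unrevealed vertices carry a free model. We call the connected components of
unrevealed cells \emph{fresh domains}.
\item Given $\tau$, $\xi$ is the FK-Ising model with coupling $2J$ on the edges
whose endpoints have equal spins. We write $\xi^\pm$ for its part with spin $\pm$.
\item Two vertices $u,v$ are connected in $\xi$ with probability
$\langle\sigma_u\sigma_v\rangle$, and in $\omega$ with probability
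$\langle\sigma_u\sigma_v\rangle^2$.
\item Let $\omega^*,\xi^*$ be the dual edges crossing no edge of $\omega$, $\xi$
respectively. Then $(\tau^*,\tau,\xi^*,\omega^*)$ is the same model on the dual
graph, with plus boundary conditions.
\end{itemize}
The pairs $(\tau,\omega)$ and $(\tau,\xi)$ make sense on non-planar graphs too.
Plus boundary conditions amount to contracting the exterior to one vertex of spin
$+$. The height function is defined by $H(v)-H(f)=\alpha\tau_v\tau^*_f$ for a
vertex $v$ of a face $f$. It vanishes on the outer face in the free case, and at
the exterior vertex in the plus case.

The next lemma is a form of the monotonicity used in \cite{Lis,GL}.

\begin{lem}\label{lem:mono}
Condition on the spins $\tau$ of a set of vertices, and on the $\xi$-states of
some edges joining them. The conditional law of $(\tau,\xi^+,-\xi^-)$ is
stochastically increasing in the conditioning. It increases if one adds edges at
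vertices conditioned to be $+$, or identifies such vertices. It decreases under
the same operations for $-$.
\end{lem}

\begin{proof}
The configuration $\tau$ with plus set $V_+$ and minus set $V_-$ has weight
$Z(V_+)Z(V_-)$. Here $Z$ is the Ising partition function with coupling $2J$ on
the induced graph, with revealed open edges contracted and revealed closed edges
deleted. For an unrevealed vertex $v\notin V$,
\[
\frac{Z(V\cup\{v\})}{Z(V)}=
\Bigl\langle 2\cosh\Bigl(2J\sum_{u\in V,\,u\sim v}\sigma_u\Bigr)\Bigr\rangle_V .
\]
By Griffiths' inequalities this increases with $V$, and under addition of edges
or identification of vertices. Holley's criterion gives the claim for $\tau$.
Monotonicity of the FK model then gives it for $\xi^\pm$.
\end{proof}

The ratio above lies between two constants, so $\tau$ has finite energy.

A \emph{quad} $Q$ is a simply connected union of cells whose boundary is divided
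into four arcs, alternately called \emph{sides} and \emph{ends}. Its
\emph{modulus} $m(Q)$ is the extremal distance between the ends. A side is
\emph{free} if no edge of the graph crosses it. By \cite[Theorem~1.1]{CDH},
crossing probabilities for the critical FK-Ising model are bounded away from $0$
and $1$ in terms of the extremal length, for all boundary conditions. In
particular, a quad with free sides is crossed from end to end with probability at
most $Ce^{-cm(Q)}$.

Results such as this one are stated for graphs bounded by a simple lattice cycle.
We apply them to the $2$-connected blocks of our domains, over which the free
current factorizes. Every boundary edge of such a block has an endpoint with a
neighbor outside the domain. Discrete and continuous extremal lengths are
comparable \cite{Che}.

\begin{lem}[{see also \cite{DLQ2}}]\label{lem:current}
The probability that two sets $X,Y$ are connected in $\omega$ is at most the
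probability that they are connected in the critical FK-Ising model on the graph
where each of them is contracted to a vertex.
\end{lem}

\begin{proof}
The union of the clusters meeting $X$ equals $S$ with probability
$w(S)Z_{G\setminus S}^2/Z_G^2$, where $w(S)$ depends only on $S$, and $Z$ is the
partition function of sourceless currents. Let $S\cap Y=\emptyset$. Contracting
$Y$ multiplies $Z_{G\setminus S}/Z_G$ by the ratio of the probabilities that
$\sigma$ is constant on $Y$, in $G\setminus S$ and in $G$. This ratio is at most
$1$ by Griffiths' inequality, so the connection probability increases. After
contracting $X$ too, it equals
$\langle\sigma_X\sigma_Y\rangle^2\le\langle\sigma_X\sigma_Y\rangle$.
\end{proof}

\subsection{Scaling limit of the clusters}

\begin{thm}[{\cite[Theorems 1.1, 1.2, 1.4 and Section 6]{DLQ1}, \cite{DLQ2}}]
\label{thm:DLQ}
Consider the free model on $D_\delta$ as in Theorem~\ref{thm:main}. The following
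converge jointly in law, the loops as families of curves.
\begin{enumerate}
\item $H$ converges to $h$.
\item The outer boundaries of the outermost clusters converge to the loops of
$\TV[-2\lambda,2\lambda]$, which form a labelled $\CLE$. Clusters of height
$\pm\alpha$ give loops of value $\pm2\lambda$. The boundaries of the holes of such
a cluster converge to the loops of the two-valued set with values $0$ and
$\pm2\alpha$ inside its limit.
\item The boundaries of the holes of the boundary cluster of $\xi^*$, which are
circuits of $\xi$, converge to the loops of $\TV[-\alpha,\alpha]$.
\end{enumerate}
The value of the limit of a hole is the height on its boundary. By duality, with
plus boundary conditions, $H$ and the holes of the boundary cluster of $\omega$
converge to $h$ and $\TV[-\alpha,\alpha]$.
\end{thm}

We also use \cite[Theorem~1.2]{DLQ2}: in any domain containing a box of size $2R$,
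the concentric box of size $R$ is connected in $\omega$ to the $r$-neighborhood
of the free boundary with a probability that tends to $0$ with $r/R$, uniformly
in the domain.

Fresh domains have rough boundaries, so we need a uniform version of
Theorem~\ref{thm:DLQ}. Let $\Omega_n$ be simply connected unions of cells, with
conformal maps $\varphi_n:\Omega_n\to\HH$. The sequence is \emph{admissible} if
the distance from $\varphi_n^{-1}(i)$ to $\partial\Omega_n$, counted in lattice
steps, tends to infinity. We transport everything to $\HH$, equipped with the
spherical metric. By Beurling's estimate, the diameters of the cells then tend to
$0$ uniformly.

\begin{prop}\label{prop:rough}
Along an admissible sequence, the convergence of Theorem~\ref{thm:DLQ} holds on
compact subsets of $\HH$, and the outer boundaries of the outermost clusters
converge as a family of curves. If the same domains are viewed from several
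points with disjoint Carath\'eodory limits, the limits are independent.
\end{prop}

\begin{proof}
We first claim that, for fixed $\eta$, with high probability no cluster of
diameter at least $\eta$ comes within a small distance of $\partial\HH$. If such
a cluster stays within $\eps$ of $\partial\HH$, it comes within $2\eps$ of one of
$C/\eta$ fixed boundary points. It then crosses a half-annulus with free sides,
which is unlikely for small $\eps$ by Lemma~\ref{lem:current}. Otherwise it meets
a fixed compact set. Rescale $\Omega_n$ so that $\varphi_n^{-1}(i)$ is at distance
$1$ from the boundary. With high probability, all clusters meeting that compact
set stay in a fixed Euclidean ball, by Lemma~\ref{lem:current}, and at a fixed
Euclidean distance from $\partial\Omega_n$, by \cite[Theorem~1.2]{DLQ2}. They
thus stay in a compact subset of $\HH$. This proves the claim.

Pass to a subsequence along which the rescaled domains have a Carath\'eodory
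limit. Fix a compact set $K$ in the limit domain, and a smooth Jordan subdomain
$D'$ which almost exhausts it. Apply Lemma~\ref{lem:mono} to $(\tau^*,\omega^*)$.
The free model on $D'_n$ is the free model on $\Omega_n$ conditioned on the
maximal dual configuration outside $D'_n$. We couple the two monotonically,
revealing one edge and its dual spins at a time. Starting from the outside of
$D'_n$, we explore through those edges which are not in $(\omega^*)^+$ for the
model on $\Omega_n$.

This exploration stays inside the outer boundaries of the clusters which leave
$D'_n$. By the claim, it ends with high probability at a circuit around $K$, close
to $\partial D'$, which is open in both models. Inside the circuit both are the
free model, and we take them equal. By the claim again, with high probability no
cluster surrounds the circuit in either model, so the heights agree too. Apply
Theorem~\ref{thm:DLQ} in $D'$, and let $D'$ increase. For several points, take
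for $D'$ a disjoint union of Jordan domains, on which the free model is a product.
\end{proof}

\section{Crossing estimates}\label{sec:crossing}

In this section, we condition on $(\tau,\xi)$ outside a quad $Q$. A side is
\emph{favorable} if every edge of the graph crossing it leads to a $+$ vertex. It
is \emph{wired} if it is bordered by a path of $\xi^+$. Free sides are favorable.
Nothing is assumed on the ends.

\begin{prop}\label{prop:RSW}
If both sides of $Q$ are favorable, they are joined in $Q$ by a path of $+$ cells
with conditional probability at least $1-Ce^{-cm(Q)}$. The same holds with $+$
and $-$ exchanged.
\end{prop}

The passage from nearly touching to touching in the proof is inspired by the
renormalization argument of \cite{DMT}.

\begin{proof}
By cutting $Q$ into disjoint quads, it suffices to obtain a positive lower bound
when $m(Q)\ge m_0$, for a constant $m_0$. Among such quads with at most $N$ cells,
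let $p_{ww}$, $p_{wf}$, $p_{ff}$ be the smallest crossing probabilities when two,
at least one, or possibly none of the favorable sides are wired. They are positive
by finite energy. We bound them below uniformly in $N$.

Map $Q$ onto $[0,m(Q)]\times[0,1]$, with horizontal sides. If the preimage of
$(m_0/2,1/2)$ is within $M$ lattice steps of $\partial Q$, Beurling's estimate
gives a path of $CM^2$ cells between the sides. The crossing probability is then
at least some $c(M)>0$. We now assume the contrary, with $M$ large, so that cells
are small in $[0,m_0]\times[0,1]$.

\emph{Step 1: removing the ends.} By Lemma~\ref{lem:mono}, we decrease the
probability of increasing events if we attach the cross-cuts $x=1$ and $x=m_0-1$
to a single vertex $g$ of spin $-$, and delete the edges crossing the sides. Call
$\{|x-m_0/2|\le2\}$ the \emph{middle}. By Lemma~\ref{lem:current}, we can fix
$m_0$ so that the cluster of $g$ avoids the middle with probability at least
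$1/2$. Given this cluster, $\tau$ is a free model on the remaining graph, and
$\xi$ dominates the $\xi$ of that model.

\emph{Step 2: two wired sides.} Proceed as in Step~1, but keep the edges crossing
the sides in the middle, and attach them to two vertices $g_1,g_2$ of spin $+$.
Without conditioning on the spins of $g,g_1,g_2$, consider the event that the
cluster of $g$ avoids the middle and $g_1,g_2$, that $\tau_g=-$, and that
$g_1,g_2$ are connected in $\xi^+$. Its probability is at least
$\frac18\langle\sigma_{g_1}\sigma_{g_2}\rangle$, with the correlation computed in
the middle. This is bounded below by \cite{CDH}. The event implies the
conditioning, hence $p_{ww}\ge c$.

\emph{Step 3: nearly crossing.} We claim that there is $c_0>0$ such that, for
every $\eps$ and all $M\ge M(\eps)$, a path of $\xi^+$ crosses
$[1,m_0-1]\times[\eps,1-\eps]$ vertically with probability at least $c_0$. Since
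$\alpha<2\lambda$, some loop of $\TV[-\alpha,\alpha]$ of value $\alpha$ makes an
excursion between two distinct boundary points. By M\"obius invariance, any two
disjoint boundary arcs are joined by such an excursion with positive probability.
In the fresh domain of Step~1, the middle parts of the two sides form a pair of
arcs which stays in a conformally compact family. The claim follows from
Proposition~\ref{prop:rough} and item~3 of Theorem~\ref{thm:DLQ}.

\emph{Step 4: touching.} Return to the original boundary conditions. Reveal the
leftmost such path $\pi$ and what lies on its left. Let $(x,\eps)$ be its lower
endpoint. For $2\eps\le r\le1/4$, follow the circle of radius $r$ around $(x,0)$
from $(x+r,0)$ until it meets $\pi$. If $\eps$ is small in terms of a given $k$,
these cross-cuts delimit $k$ disjoint unrevealed quads of modulus at least $m_0$.
Each has one side on $\pi$, which is wired, and one on the lower side of $Q$. The
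same holds at the upper endpoint. It suffices to cross one quad of each family.
Writing $f(p)=1-(1-p)^k$, we get
\[
p_{wf}\ge\min\{c(M),\,c_0f(p_{ww})f(p_{wf})\},\qquad
p_{ff}\ge\min\{c(M),\,c_0f(p_{wf})^2\}.
\]
Fix $k>4/c_0$ with $f(p_{ww})\ge1/2$; this fixes $\eps$ and $M$. As
$f(p)\ge\frac12\min\{kp,1\}$ and $p_{wf}>0$, the first inequality gives
$p_{wf}\ge\min\{c(M),c_0/4\}$. The second then bounds $p_{ff}$.
\end{proof}

Consider an admissible sequence with boundary points $a_n,b_n$, mapped to $0$ and
$\infty$. Color the exterior $+$ along the right arc and $-$ along the left arc,
\emph{without changing the law}, which remains the free model. Let $\gamma_n$ be
the resulting interface from $a_n$ to $b_n$. A \emph{Loewner curve} is a
continuous curve of strictly increasing capacity which generates a Loewner chain
with continuous driving function.

\begin{cor}\label{cor:tight}
The curves $\gamma_n$ are tight, uniformly over admissible sequences. Any limit
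$\gamma$ is a Loewner curve, and the convergence holds in the capacity
parametrization. If $\gamma$ first hits $[x,\infty)$ at time $t$, where $x>0$ is
fixed, then with high probability $\gamma_n$ touches the right boundary at a time
$t+o(1)$. The same holds on the left.
\end{cor}

\begin{proof}
Stop $\gamma_n$ at a stopping time. Consider a quad in the slit domain with both
sides on the right boundary. These sides are favorable, and a $+$ path between
them prevents $\gamma_n$ from crossing the quad. The left boundary is symmetric.
So Proposition~\ref{prop:RSW} gives Condition~C2 of Kemppainen and Smirnov, and
the first two statements are \cite[Theorem~1.5]{KS}.

Next, stop $\gamma_n$ when it comes within $\eps$ of $[x,\infty)$. Circles of radii
$2\eps$ and $\sqrt\eps$ around the nearest boundary point delimit a quad of large
modulus. Its sides are on the left of $\gamma_n$ and on the free right boundary,
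so both are favorable to $-$. A $-$ path between them forces $\gamma_n$ to touch
the right boundary before leaving the region cut off by the outer cross-cut. This
takes a small amount of capacity time.
\end{proof}

\section{Exploration along an interface}\label{sec:exploration}

In this section, we describe the subsequential limits of $\gamma_n$ together with
the clusters that it meets.

\subsection{Markov property}

A cluster is \emph{discovered} when $\gamma_n$ first runs along one of its cells.
Let $\Gamma_n$ be the family of outer boundaries of outermost clusters. Each is
labelled by its spin, and marked by its discovery time in $[0,\infty]$.

Let $\cM$ be the set of all limit laws of $(\gamma_n,\Gamma_n)$ along admissible
sequences. We allow the domains to be random, chosen before the configuration.
Then $\cM$ is convex. It is compact by Proposition~\ref{prop:rough},
Corollary~\ref{cor:tight} and diagonal extraction. Under any law in $\cM$, the
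curve $\gamma$ is a Loewner curve, $\Gamma$ is a labelled $\CLE$, and $\gamma$
does not enter the interior of any loop.

Write $T(L)$ for the mark of $L$. If it is finite, the \emph{root} $\gamma(T(L))$
lies on $L$. Let $E_s$ be the union of $\gamma[0,s]$ and of the filled loops with
$T(L)\le s$, and let $(\cF_s)$ be the right-continuous filtration of these data.
Let $D_s$ be the unbounded component of $\HH\setminus E_s$, and $G_s:D_s\to\HH$
the conformal map with $G_s(z)-z\to0$ at infinity.

\begin{lem}\label{lem:markov}
Consider a law in $\cM$, and a finite stopping time $S$.
\begin{enumerate}
\item Given $\cF_S$, the undiscovered loops form independent labelled $\CLE$'s in
the components of $\HH\setminus E_S$.
\item A discovered loop $L$ meets the closure of $\bigcup_{s<T(L)}E_s$ only at its
root.
\item After any time $s$, $\gamma$ visits no bounded component of
$\HH\setminus E_s$, and does not stay in $E_s\cup\RR$ for an interval of time.
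\item Map the future of $\gamma$ and the loops in $D_S$ by $G_S$, translate the
starting point to $0$, and rescale by any constant. Given any event of $\cF_S$ of
positive probability, the result has a law in $\cM$.
\end{enumerate}
\end{lem}

\begin{proof}
Call $s$ \emph{regular} if almost surely no loop has mark $s$. Fix a countable
dense set of regular times. At a regular time, the discovered set converges to
$E_s$, and the fresh domains outside it converge in the Carath\'eodory sense.
Item~1 then follows from Proposition~\ref{prop:rough}. It extends to stopping
times by approximation from above.

By item~1, for $s<T(L)$ the loop $L$ is compactly contained in a component of
$\HH\setminus E_s$. Item~2 follows, since $\gamma$ is continuous and $\CLE$ is
locally finite.

At a regular time $s$, the final part of $\gamma_n$ is the interface of the fresh
domain adjacent to $b_n$. By Corollary~\ref{cor:tight} we may assume that, after
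uniformization, it converges to a Loewner curve $\gamma^{(s)}$. The excursions of
$\gamma^{(s)}$ in $\HH$ are the images of those of $\gamma$ in $D_s$.

Let $z$ lie in a bounded component of $\HH\setminus E_{s_1}$, and let $s_0\le s_1$
be the time at which it is cut off from infinity. If $\gamma[0,s_0]$ separates $z$
from infinity, then $\gamma$ never visits $z$, being a Loewner curve. Otherwise,
consider the simply connected unbounded component of
$\HH\setminus\gamma[0,s_0]$. In it, the discovered loops form a locally finite
family of disjoint closed sets. By the Phragm\'en--Brouwer property, a single loop
$L$ separates $z$ from infinity, and $T(L)<s_0$ by item~2. Take a regular
$s\in(T(L),s_0)$. Then $\gamma^{(s)}$ swallows $G_s(z)$, and so never visits it.
This is the first half of item~3.

Suppose that $\gamma$ stays in $E_{s_1}\cup\RR$ for an interval of time after
$s_1$. Being a Loewner curve, it must then follow an arc of a discovered loop $L$,
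away from its root. For a regular $s$ slightly larger than $T(L)$, this arc lies
on $\partial D_s$, away from the rest of $E_s$. So $\gamma^{(s)}$ would run along
$\RR$, which is impossible.

By item~3, $\gamma^{(s)}$ is the image of the future of $\gamma$. Given an event of
the discrete past, the fresh domains adjacent to $b_n$ form a random admissible
sequence. This gives item~4 for regular times and continuity events. The general
case follows by approximation, since $\cM$ is convex and closed.
\end{proof}

Let $\bar\gamma$ be the curve obtained by inserting each discovered loop at its
root, counterclockwise for $+$ loops and clockwise for $-$ loops. We call $\gamma$
its \emph{trunk}. The curve $\bar\gamma$ is continuous by local finiteness. It is
non-crossing because $+$ loops lie on the right of $\gamma$ and $-$ loops on the
left. By items 2 and 3, it stays in the closure of the unbounded component of its
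past, and does not follow its past or $\RR$. It is therefore a Loewner curve
\cite[Proposition~6.12]{IG1}.

Parametrize $\bar\gamma$ by capacity, with Loewner maps $g_t$ and driving function
$W_t$. While a loop is being traced, let $O_t$ be the image of its root such that
the interval between $O_t$ and $W_t$ is the image of the inner side of the loop.
At other times set $O_t=W_t$. Put
\[
B_t=\tfrac12(W_t-O_t).
\]
This process is continuous, and its positive and negative excursions correspond
to the $+$ and $-$ loops.

\emph{The law of $(W,B)$ is a continuous function on $\cM$.} Indeed, distinct
discovered loops have distinct marks, so convergence of $(\gamma,\Gamma)$ implies
uniform convergence of $\bar\gamma$. As the limit is a Loewner curve, the capacity
parametrizations converge. Beurling's estimate then gives the convergence of $W$,
and of the harmonic measure of the inner side of the current loop, which
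determines $B$.

\subsection{Tracing the loops}

The discrete model has no simple Markov property in the middle of the boundary of
a cluster. We recover one in the continuum. For an open set $U$, let $h^U$ be the
zero-boundary part of $h$ in $U$. Let $\mathbb D_r$ be the open disc of radius $r$
around $0$, and $\bar\eta$ the standard exploration of Appendix~\ref{app}.

\begin{lem}\label{lem:arc}
Let $h$ be a zero-boundary GFF in $\HH$, let $0<r<\rho$, and let $U$ be open with
$\overline U\cap\overline{\mathbb D}_\rho=\emptyset$. There is a labelled arc,
which is a function of $h-h^U$, with the following property. Suppose that exactly
one $\CLE$ loop of $h$ meets both $\overline{\mathbb D}_r$ and
$\partial\mathbb D_\rho$, and that this loop meets $\overline U$. Then the arc
starts on this loop inside $\mathbb D_\rho$, and follows it, with its orientation,
until it first meets $\overline U$.
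\end{lem}

\begin{proof}
Let $K^*$ be the hull generated by $\overline{\mathbb D}_r$ and by the loops which
meet it and lie in $\mathbb D_\rho$. Call a hull $K\subset K^*$ \emph{clean} if it
is a local set determined by $h$, with zero boundary values, and if the loops
outside $K$ are the $\CLE$ of the remaining field. The empty hull is clean.

If a clean hull does not contain $\mathbb D_r\cap\HH$, an arc of
$\partial\mathbb D_r$ is a cross-cut of its complement. The region that it cuts
off lies in $K^*$. Start the exploration $\bar\eta$ of the remaining field from a
boundary point of this region. Stop when its trunk reaches the cross-cut, or when
it hits $\partial\mathbb D_\rho$. In the first case we obtain a strictly larger
clean hull. In the second case we are tracing a loop which meets
$\overline{\mathbb D}_r$; we call the set \emph{frozen} and extend it no further.

The class of local sets determined by $h$ which are almost surely clean or frozen
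is stable under increasing limits. So it contains a set whose expected capacity
cannot be increased by extending it. This set is almost surely frozen or contains
$\mathbb D_r\cap\HH$. Under the assumption of the lemma the latter is impossible,
since loops outside a clean hull do not touch it. Continue the frozen exploration
until it meets $\overline U$ or closes its loop. We get a local set which avoids
$U$ and is a function of $h$. It is therefore a function of $h-h^U$.
\end{proof}

\begin{prop}\label{prop:BM}
Under any law in $\cM$, $B$ is a standard Brownian motion in the filtration of
$\bar\gamma$.
\end{prop}

\begin{proof}
Build a GFF $h$ with $\CLE$ equal to $\Gamma$, by adding independent fields inside
the loops. By Lemma~\ref{lem:markov}, the union of $\gamma[0,s]$ and of the loops
discovered by time $s$ is a local set. Its harmonic function is $\pm2\lambda$
inside these loops and $0$ elsewhere.

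We show that $\bar\gamma[0,t]$ is local too. Fix a finite union of balls $U$, and
let $T$ be the first time $s$ at which the above set meets $\overline U$. By
locality, $h^U$ is independent of the $\sigma$-field $\mathcal H$ generated by
$h-h^U$ and by the events $F\cap\{s<T\}$, $F\in\cF_s$. This $\sigma$-field
determines $\gamma[0,T]$ and the loops discovered before $T$.

If $\gamma(T)\notin\overline U$, a loop $L$ rooted at $\gamma(T)$ meets
$\overline U$. For rational $s<T$, apply Lemma~\ref{lem:arc} to the field in $D_s$,
uniformized with the tip at $0$. Take $\rho$ small, then $r$ small, then $s$ close
to $T$. By local finiteness and Lemma~\ref{lem:markov}, $L$ is then the only loop
meeting both $\overline{\mathbb D}_r$ and $\partial\mathbb D_\rho$. As $\rho\to0$,
the arcs given by the lemma converge to the arc of $L$ from its root to
$\overline U$. So $\bar\gamma$, stopped on hitting $\overline U$, is
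$\mathcal H$-measurable. This proves locality.

Let $h_t$ be the harmonic function of $\bar\gamma[0,t]$ in the unbounded
component. If no loop is being traced, $h_t=0$. If a loop $L$ is being traced,
apply the tower property at the time when $L$ is completed. It shows that $h_t(z)$
is $\pm2\lambda$ times the conditional probability that $L$ surrounds $z$. The
rest of $L$ is a cross-cut from $W_t$ to $O_t$. So this probability tends to $1$
on the interval between them, and to $0$ outside. Since $h_t$ is bounded and
harmonic,
\[
h_t(z)=\frac{2\lambda}{\pi}\bigl(\arg(g_t(z)-W_t)-\arg(g_t(z)-O_t)\bigr).
\]
Both $h_t(z)$ and $h_t(z)^2+\frac1{2\pi}\log\mathrm{CR}_t(z)$ are local
martingales, where $\mathrm{CR}_t$ is the conformal radius. Stop when the hull
leaves a bounded set, and let $y\to\infty$. Then
\[
h_t(iy)=\frac{4\lambda B_t}{\pi y}+O(y^{-2}),\qquad
\log\mathrm{CR}_t(iy)=\log 2y-\frac{4t}{y^2}+O(y^{-3}).
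\]
As $\lambda^2=\pi/8$, both $B_t$ and $B_t^2-t$ are local martingales.
\end{proof}

\section{Identification of the interface}\label{sec:drift}

In this section, we show that $\cM$ has a single element. Let $\ell$ be the local
time of $B$ at $0$, and $P_t=\mathrm{p.v.}\int_0^t ds/B_s$. During an excursion of
$B$, the Loewner equation gives $dO=-dt/B$. Hence the continuous adapted process
\[
A=O+P
\]
is constant on every excursion interval. We call it the \emph{drift}. If
$A=\mu\ell$ for a constant $\mu$, then $\bar\gamma$ is by definition an
$\SLE^{\langle\mu\rangle}(-2)$.

Let $\ell^{-1}$ be the inverse local time, $\tilde A_u=A_{\ell^{-1}(u)}$, and
$\cG_u$ the $\sigma$-field of $\bar\gamma$ at time $\ell^{-1}(u)$. A stopping time
at which $B=0$ is almost surely not the start of an excursion. So item~4 of
Lemma~\ref{lem:markov} applies at such a time.

\subsection{Regularity of the drift}

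\begin{prop}\label{prop:lip}
Under any law in $\cM$, $\tilde A$ is almost surely Lipschitz.
\end{prop}

\begin{proof}
Fix $r>0$ and a stopping time $S$ with $B_S=0$. Let $S'$ be the first time
$t\ge S$ at which $|W_t-W_S|\ge r$, $|B_t|\ge r$ or $t-S\ge r^2$. A \emph{step}
runs from $S$ to the first zero of $B$ after $S'$. Both $A$ and $\ell$ are
constant between $S'$ and the end of the step. In the next two displays,
expectations are conditional on the past at time $S$.

On $[S,S']$, the process $O$ moves by at most $3r$. By Brownian scaling, the
supremum of $|P_t-P_S|$ over $[S,S+r^2]$ has mean $Cr$. Therefore
\[
\EE\sup_{[S,S']}|A-A_S|\le Cr .
\]
For $S=0$ and $r=1$, the time $S'$ is a positive lower semicontinuous function of
$(W,B)$. By compactness of $\cM$, its mean is at least some $c>0$ under every law
in $\cM$. By item~4 of Lemma~\ref{lem:markov}, $\EE[S'-S]\ge cr^2$ in general. So
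\[
\EE[\ell_{S'}-\ell_S]=\EE|B_{S'}|\ge\frac{\EE[B_{S'}^2]}{r}
=\frac{\EE[S'-S]}{r}\ge cr .
\]

Fix $u<u'$, and make successive steps from $\ell^{-1}(u)$ until the local time
exceeds $u'$. The overshoot has mean at most $r$. The expected number of steps is
thus at most $(u'-u+r)/(cr)$. Summing the first bound and letting $r\to0$ gives
\[
\EE\bigl[\,|\tilde A_{u'}-\tilde A_u|\bigm|\cG_u\bigr]\le C(u'-u).
\]
It follows that the total variation $V$ of $\tilde A$ is finite, and that
$Cu-V_u$ is a submartingale. This submartingale is continuous and of finite
variation, so it is nondecreasing.
\end{proof}

\subsection{Spin-flip symmetry}

\begin{lem}\label{lem:flip}
If $\gamma$ is an $\SLE(\rho,-2-\rho)$ under a law in $\cM$, with
$\rho\in(-2,0)$, then $\rho=-1$.
\end{lem}

\begin{proof}
The \emph{size} of a curve in $\overline\HH$ is the limit, as $y\to\infty$, of
$\pi y$ times its harmonic measure seen from $iy$. Let $Y$ be the event that the
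last side of $\RR$ touched by $\gamma$ before it reaches size $1$ is the right
one. Define $Y_n$ in the same way for $\gamma_n$. We compute $\PP(Y)$ in two ways.

A \emph{crossing arc} is an interface between cells of $\Omega_n$ which joins the
left boundary to the right boundary. The curve $\gamma_n$ traverses all crossing
arcs in order, and this is its only way to pass from one side to the other. At
the end of a crossing arc, its size equals that of the arc. Consider the last
crossing arc of size less than $1$, if there is one. Then $Y_n$ holds exactly
when this arc is traversed from left to right, that is, when the cells just
beyond it are $-$. The map $\tau\mapsto-\tau$ preserves the law and the family of
crossing arcs, and reverses this sign. So $Y_n$ has probability $1/2$ given that
the arc exists.

The limit $\gamma$ is simple, touches both sides at arbitrarily small times, and
is almost surely off $\RR$ when its size is $1$. Each of its visits to $\RR$ is a
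limit of first hitting times of half-lines with rational endpoints. By
Corollary~\ref{cor:tight}, the arc exists with probability tending to $1$, and
$\PP(Y_n)\to\PP(Y)$. Thus $\PP(Y)=1/2$.

Now let $U_t$ be the driving function of $\gamma$, and $V^-_t\le U_t\le V^+_t$ its
force points. The size is $\Delta=V^+-V^-$. With $\theta=(\rho+2)/2$ and a
Brownian motion $\beta$,
\[
d\Delta=\Bigl(\frac2{U-V^-}+\frac2{V^+-U}\Bigr)dt,\qquad
d(U-V^-)=2\,d\beta+\theta\,d\Delta .
\]
In the time scale $\log\Delta$, the ratio $Z=(U-V^-)/\Delta$ is therefore a
diffusion with generator $z(1-z)\partial_z^2+(\theta-z)\partial_z$, reflected at
$0$ and $1$. It is stationary by scale invariance. Its invariant law is
$\mathrm{Beta}(\theta,1-\theta)$, and its normalized scale function is the
distribution function of $\mathrm{Beta}(1-\theta,\theta)$.

The event $Y$ says that the last endpoint visited by $Z$ before time $0$ is $1$.
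By reversibility, $\PP(Y)=\PP(Z'<Z_0)$, where $Z_0$ and $Z'$ are independent and
have these two Beta laws, respectively. The ratio of their densities is
$(z/(1-z))^{2\theta-1}$, which is strictly monotone unless $\theta=1/2$. So
$\PP(Y)=1/2$ forces $\theta=1/2$.
\end{proof}

\begin{thm}\label{thm:chordal}
Along any admissible sequence, $(H,\gamma_n)$ converges in law, in uniformizing
coordinates, to $(h,\eta)$, where $\eta$ is the zero level line of $h$ from $0$ to
$\infty$. The convergence holds jointly with that of
Proposition~\ref{prop:rough}.
\end{thm}

\begin{proof}
Fix a law in $\cM$. By Proposition~\ref{prop:lip} and Fubini's theorem, for almost
every $u$ the process $\tilde A$ is almost surely differentiable at $u$. Fix such
a $u$. The derivative $\mu_u$ equals the left derivative, so it is
$\cG_u$-measurable.

Let $\mu$ be in the support of the law of $\mu_u$. Condition on
$\{|\mu_u-\mu|<1/k\}$, restart at time $\ell^{-1}(u)$, and rescale by $1/r_k$. By
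Lemma~\ref{lem:markov} this gives a law $\PP_k\in\cM$. Under $\PP_k$, the drift as
a function of local time is
\[
v\longmapsto\frac{\tilde A_{u+r_kv}-\tilde A_u}{r_k}.
\]
If $r_k\to0$ fast enough, it converges in probability to $v\mapsto\mu v$. Let
$\PP_\infty\in\cM$ be a subsequential limit of $\PP_k$. The laws of $(W,B)$
converge, and $P,\ell$ are measurable functions of $B$, whose law is fixed. Hence
$A=\mu\ell$ under $\PP_\infty$.

By Theorem~\ref{thm:MSW}, the trunk under $\PP_\infty$ is an $\SLE(\rho,-2-\rho)$,
with $\rho=-1$ only if $\mu=0$. Lemma~\ref{lem:flip} gives $\mu=0$. So $\mu_u=0$
almost surely, for almost every $u$. Since $\tilde A$ is Lipschitz, $A=0$.

Thus $\bar\gamma$ has the law of the standard exploration $\bar\eta$. For both
curves, the undiscovered loops form independent labelled $\CLE$'s in the remaining
components. So $(\gamma,\Gamma)$ has the law of $(\eta,\Gamma)$. As $\eta$ is a
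function of $\Gamma$, and $\Gamma$ is a function of the limit $h$ of $H$, the
joint convergence follows.
\end{proof}

Suppose that the domains are uniformly bounded and converge in the Carath\'eodory
sense to a Jordan domain. Karrila \cite{Kar} shows that, under the
Kemppainen--Smirnov condition, convergence in uniformizing coordinates implies
convergence in the plane to the conformal image of the limit. The marked points
must be \emph{close approximations} of their limits in his sense, and such
approximations can always be chosen. This gives Theorem~\ref{thm:intro}.

\section{Wilson's conjecture}\label{sec:wilson}

In this section, we work in the setting of Theorem~\ref{thm:main}, and curves
converge in the Euclidean metric.

\subsection{Loops around a point}

In a domain with free boundary conditions, call \emph{arc} an interface between
cells of the domain with both endpoints on the boundary. The arcs cut the domain
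into \emph{regions}. The spin is constant along the inner boundary of a region.

\begin{lem}\label{lem:region}
Let uniformly bounded domains, carrying the free model, converge in the
Carath\'eodory sense to a Jordan domain containing $z$. The boundary of the region
containing $z$ converges to the loop of $\TV[-\lambda,\lambda]$ around $z$, and its
spin to the sign of that loop. This holds jointly with
Proposition~\ref{prop:rough}.
\end{lem}

\begin{proof}
The interfaces between all pairs of points of a countable dense subset of the
boundary converge jointly, since each limit is a function of $h$. Suppose that the
loop $L$ of $\TV[-\lambda,\lambda]$ around $z$ has value $\lambda$; the other case
is symmetric. Choose $x,y\notin L$ in the dense set such that $L$ touches both
boundary arcs between them. Then $L$ contains two excursions joining these arcs.
The level line from $x$ to $y$ follows the first excursion, then the left part of
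$L$, then the second excursion. The level line from $y$ to $x$ follows the same
two excursions and the right part of $L$.

By Theorem~\ref{thm:chordal} and Corollary~\ref{cor:tight}, the two discrete
interfaces have two consecutive crossing arcs converging to these excursions. The
region between these arcs has spin $+$, and is bounded by the corresponding pieces
of the two interfaces. Its boundary converges to $L$, so it contains $z$ with high
probability.
\end{proof}

\begin{prop}\label{prop:nested}
For every $z\in D$ and $k\ge1$, the $k$-th outermost XOR loop around $z$ converges,
jointly with $H$, to the $k$-th loop around $z$ of $\cL_0(h)$ in the plus case, and
of $\cL_\alpha(h)$ in the free case.
\end{prop}

\begin{proof}
We construct a decreasing sequence of fresh domains containing $z$. Each is
surrounded by cells of constant height $p$, has boundary height $m=p\pm\alpha$,
and converges to a Jordan domain in which $h$ is a GFF with boundary value $m$. In
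the free case we start from $D_\delta$, with $p=\alpha$. In the plus case we start
from the hole of the boundary cluster containing $z$, with $p=0$, using
Theorem~\ref{thm:DLQ}.

In the current domain, reveal all clusters adjacent to the boundary or to an arc.
By Lemma~\ref{lem:region}, the region containing $z$ converges to a component $R$
of the complement of $\TV[m-\lambda,m+\lambda]$. Suppose for definiteness that
$m=p+\alpha$.
\begin{itemize}
\item If $R$ has value $m+\lambda=p+\alpha+\lambda$, the cells along the inner
boundary of the region have height $p+2\alpha$. This boundary is the next XOR loop
around $z$. We replace $p$ by $p+2\alpha$.
\item If $R$ has value $m-\lambda$, these cells have height $p$, and no XOR loop
around $z$ touches the boundary of the current domain.
\end{itemize}
The large revealed clusters inside the region converge to the $\CLE$ loops in $R$
which touch $\partial R$. Indeed, the other clusters lie in fresh domains, so by
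Proposition~\ref{prop:rough} their limits do not touch $\partial R$.

These touching loops are the loops of value $m\pm2\lambda$ of the two-valued set
with values $m$ and $m\pm2\lambda$ in $R$, where $m\pm\lambda$ is the value of $R$.
If none of them surrounds $z$, the next fresh domain converges to a component of
value $m$. Otherwise $z$ lies in a hole of a revealed cluster. By
Proposition~\ref{prop:rough}, this hole converges to a component of value $m$ or
$m\pm2\alpha$ of a further two-valued set. In both cases we can iterate.

In the limit we obtain an iteration of two-valued sets of $h$. The value at $z$
stays in $[p-\alpha-\lambda,\,p+\alpha+\lambda]$, and reaches an endpoint exactly
when the next XOR loop is found. This happens at each round with probability
$1/2$. By Appendix~\ref{app}, the limit of that loop is the loop of
$\TV[p-\alpha-\lambda,\,p+\alpha+\lambda]$ around $z$. This is the recursion
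defining $\cL_p$.
\end{proof}

\subsection{Absence of thin loops}

\begin{lem}\label{lem:thin}
For all $\eps,\theta>0$ there is $r>0$ such that, for small $\delta$, with
probability at least $1-\theta$ every XOR loop of diameter at least $\eps$
surrounds a disc of radius $r$.
\end{lem}

\begin{proof}
We start with a one-sided estimate. Consider an admissible sequence of subdomains,
and condition on the outside. Let $I$ be a favorable boundary arc whose harmonic
measure from the base point is bounded below. We claim that, with probability
arbitrarily close to $1$, a $+$ path joins $I$ to a $+$ circuit surrounding a
hyperbolic disc of fixed radius, at bounded hyperbolic distance from the base
point. The radius and the distance depend on the probability required.

This event is increasing. By Lemma~\ref{lem:mono}, we may make $I$ free and attach
the rest of the boundary to a vertex of spin $-$. By Lemma~\ref{lem:current}, with
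high probability the cluster of this vertex avoids a small conformal half-disc on
$I$. In the remaining fresh domain, consider an interface whose right boundary arc
is part of the diameter of this half-disc. By Theorem~\ref{thm:chordal}, it
discovers a macroscopic $+$ cluster with high probability. This cluster is joined
to $I$ by the $+$ cells on the right of the interface, and it surrounds a
macroscopic hole. The claim follows.

Apply the claim in small disjoint neighborhoods of finitely many arcs of
$\partial D$. The resulting $+$ paths show that, for small $\eps'$, with high
probability no loop of diameter $\eps$ stays within $\eps'$ of $\partial D$. Any
other such loop crosses one of finitely many fixed rectangles $R$. We may take the
crossing to be horizontal, and assume that the rectangle $R'$, three times taller
and with $R$ as its middle third, is compactly contained in $D$.

Reveal the interfaces crossing $R'$ horizontally, one at a time from the bottom,
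as long as they avoid its top third. Each of them has constant spin on its upper
side, and the domain above it is unrevealed. This domain contains the top third of
$R'$, where we put the base point. By the claim and Koebe's theorem, with
conditional probability at least $1-\theta'$ the crossing is joined, by a path of
its upper spin, to a circuit of that spin surrounding a Euclidean disc of radius
$r(\theta')$.

The discs of different crossings are disjoint. Taking $\theta'=1/2$ shows that the
number of crossings is tight. Taking $\theta'$ small then shows that, with high
probability, all of them have such a disc. The same holds from the top. So every
crossing of $R$ has a disc attached on each side, and one of the two is inside the
loop to which the crossing belongs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\eps$ and $\theta$, take $r$ from Lemma~\ref{lem:thin}, and choose a finite
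$r/2$-net $(z_i)$ of $D$. With probability at least $1-\theta$, every XOR loop of
diameter at least $\eps$ surrounds the disc of radius $r/2$ around some $z_i$.

The conformal radii of the successive limit loops around $z_i$ tend to $0$. By
Proposition~\ref{prop:nested} there is thus $k$ such that, with probability at
least $1-2\theta$, every XOR loop of diameter at least $\eps$ is among the first
$k$ loops around some $z_i$. These loops converge jointly, since their limits are
functions of $h$. Conversely, every loop of the limit family surrounds a rational
point, and so is a limit of XOR loops. If its diameter exceeds $\eps$, it is
therefore one of the finitely many limits just considered. This gives the required
matching.
\end{proof}

\appendix

\section{Local sets and level lines of the Gaussian free field}\label{app}

We state here the continuum results used in the paper.

\subsection{Local sets}

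A random closed set $K$, possibly carrying a parametrization and labels, is
\emph{local} for $h$ if the following holds for every finite union of balls $U$:
given $h-h^U$, the event $\{K\cap\overline U=\emptyset\}$, and $K$ on this event,
are independent of $h^U$. Conditionally on $K$ and on the field near $K$, the field
outside $K$ is then a zero-boundary GFF plus a harmonic function $h_K$
\cite{SS13}. Closures of increasing unions of local sets determined by $h$ are
local. For a continuous increasing family of local sets $K_t$, both $h_{K_t}(z)$
and $h_{K_t}(z)^2+\frac1{2\pi}\log\mathrm{CR}_t(z)$ are local martingales
\cite{SS13,IG1}.

\subsection{Two-valued sets}

The following facts are from \cite{ASW,AS18}. Consider a GFF with boundary value
$m\in(x,y)$, where $y-x\ge2\lambda$. There is a unique thin local set $\TV[x,y]$,
connected to the boundary, whose harmonic function takes only the values $x$ and
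$y$. It is a function of the field. The components of its complement are Jordan
domains, whose boundaries are its \emph{loops}. Some loops of value $y$ touch the
boundary, at more than one point, if $y-m<2\lambda$. Suppose that an iteration of
two-valued sets keeps the values in $[x,y]$, and almost surely stops at $x$ or $y$
around any given point. Then it produces $\TV[x,y]$.

Let $m=0$. The loops of $\TV[-2\lambda,2\lambda]$ form a $\CLE$ with independent
fair labels. They are simple, disjoint, locally finite, and do not touch the
boundary. The set $\TV[-\lambda,\lambda]$ is the closure of the union of the zero
level lines between the points of a dense subset of the boundary. Inside one of
its loops, of value $\pm\lambda$, consider the two-valued set with values $0$ and
$\pm2\lambda$. Its loops of value $\pm2\lambda$ are the $\CLE$ loops touching the
boundary of that component.

\subsection{Explorations of $\CLE$}

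For a Brownian motion $B$ with local time $\ell$ and principal value $P$, the
process $\SLE^{\langle\mu\rangle}(-2)$ is the Loewner chain driven by
$2B-P+\mu\ell$ \cite{She}.

\begin{thm}[{\cite[Proposition~5.3]{MSW}, see also \cite{Leh}}]\label{thm:MSW}
The process $\SLE^{\langle\mu\rangle}(-2)$ is generated by a curve, made of a
simple trunk and of the loops traced during the excursions of $B$. The trunk is an
$\SLE(\rho,-2-\rho)$, where $\mu\mapsto\rho$ is an increasing bijection from $\RR$
onto $(-2,0)$ sending $0$ to $-1$.

For $\mu=0$, this is the law of the curve $\bar\eta$ obtained from the zero level
line $\eta$ of $h$ by inserting the $\CLE$ loops that it touches. The curve
$\bar\eta$ is a function of the labelled $\CLE$, and is a local set when stopped
at a stopping time. Whenever no loop is being traced, its boundary values outside
the loops are zero, and the undiscovered loops are the $\CLE$'s of the remaining
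fields.
\end{thm}

\end{document}
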